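\documentclass[11pt]{amsart}
\usepackage[left=1.3in,right=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{Conjecture}[theo]{Conjecture}
\newtheorem{Opro}[theo]{Open Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\al}{\alpha}
\newcommand{\dt}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\sym}{\mathrm{sym}}

\title[Arnold diffusion without a cusp]{Arnold diffusion without a cusp and without a small parameter for Hamiltonians with a mirror symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

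\begin{abstract}
We prove that Arnold diffusion is open and dense in a full neighborhood of a convex integrable Hamiltonian, within the class of systems
$$
H(x,y)=h(y)+P(x,y),\qquad x\in\T^n,\ y\in\R^n,\quad n\geq 3,
$$
that are invariant under one reflection $(x_1,y_1)\mapsto(-x_1,-y_1)$. The orbits visit any finitely many prescribed balls centered on the equator $\{y_1=0\}$ of the energy surface. No cusp is removed from the neighborhood. The result follows from a theorem with no small parameter: any Tonelli Hamiltonian with this symmetry diffuses along its whole equator after the addition of almost any symmetric potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the instability of the action variables $y$ in the system
\begin{equation}\label{EqHam}
H(x,y)=h(y)+P(x,y),\qquad (x,y)\in T^*\T^n,\quad n\geq3,
\end{equation}
where $\T^n=\R^n/\Z^n$. The function $h$ is $C^2$ and superlinear, with positive definite Hessian.

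When $P$ is small and the system is smooth enough, KAM tori fill most of the phase space. They do not separate the energy levels, and Arnold showed by an example \cite{A64} that orbits can travel between them. He expected this to be the rule.

\begin{Conjecture}[\cite{A66}]
For a typical small $P$, any two neighborhoods of tori $y=y'$ and $y=y''$ on the same energy level are joined by an orbit.
\end{Conjecture}

For smooth convex systems the conjecture has been proved with ``typical'' understood in the \emph{cusp-residual} sense of Mather \cite{M04}. See Cheng \cite{C19} and Kaloshin--Zhang \cite{KZ} for the lowest dimension, Bernard--Kaloshin--Zhang \cite{BKZ} for a drift of order one in all dimensions, and Cheng--Xue \cite{CX} for arbitrary neighborhoods in all dimensions. In these theorems one first chooses a generic direction $P_0$. One then takes $P=\eps P_0$, with $\eps$ below a threshold that depends on $P_0$ and has no uniform lower bound. The resulting set of perturbations is not known to be dense in any ball about $P=0$. These theorems therefore leave room for open sets of systems without diffusion arbitrarily close to $h$.

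We remove the cusp, and then the smallness of $P$ as well, for systems with one discrete symmetry.

\begin{defi}
Let $R(x_1,x_2,\ldots,x_n)=(-x_1,x_2,\ldots,x_n)$. A function on $T^*\T^n$ is \emph{symmetric} if it is invariant under $(x,y)\mapsto(Rx,Ry)$. The symmetric $C^r$ functions form the space $C^r_\sym$.
\end{defi}

A potential is symmetric exactly when it is even in $x_1$. Its dependence on the other angles is unrestricted. Fix $E>\min h$ and a closed ball $\Omega$ about the origin that contains $\{h\leq E+1\}$. An orbit \emph{visits} the open ball $B_\varrho(y')$ if $y(t)\in B_\varrho(y')$ at some time $t$.

\begin{theo}\label{ThmMain}
Let $n\geq3$ and $2\leq r\leq\infty$, and let $h$ be symmetric. For every $\varrho>0$ there is $\eps_0>0$ with the following property. Let $y^1,\ldots,y^k$ be any points of the equator $h^{-1}(E)\cap\{y_1=0\}$. Then, for an open and dense set of $P$ in the ball
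$$
\{P\in C^r_\sym(\T^n\times\Omega):\ \|P\|_{C^2}<\eps_0\},
$$
the system \eqref{EqHam} has an orbit of energy $E$ that visits $B_\varrho(y^1),\ldots,B_\varrho(y^k)$ in this order. The same is true in the space of potentials $C^r_\sym(\T^n)$.
\end{theo}

The restriction to the equator becomes milder as $n$ grows. For $h=\frac12\|y\|^2$, a ball $B_{3\varrho}(y)$ with $h(y)=E$ contains an equatorial ball of radius $\varrho$ whenever $|y_1|\leq\varrho$. The remaining centers make up a fraction at most $2e^{-n\varrho^2/4E}$ of the sphere.

Far from integrability the tori $y=c$ are replaced by the Aubry sets $\widetilde\cA(c)$, and $h$ by Mather's function $\al$ (see Appendix \ref{AppMather}). Following \cite{HSY}, we say that a property holds for \emph{almost every} $V\in C^r_\sym(\T^n)$ if there is a compactly supported probability measure $\nu$ on this space such that, for every $V_0$, the property holds at $V_0+V$ for $\nu$-almost all $V$. Such a property holds on a dense set.

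\begin{theo}\label{ThmTonelli}
Let $H$ be any symmetric Tonelli Hamiltonian on $T^*\T^n$, $n\geq3$. Let $E\in\R$ and $2\leq r\leq\infty$. For almost every $V\in C^r_\sym(\T^n)$ the following holds for $H+V$, provided $E>\min\al$. Let $c^1,c^2,\ldots$ be any sequence in the equator
$$
Z=\{c\in\R^n:\ \al(c)=E,\ c_1=0\},
$$
and let $U_i$ be any neighborhood of $\widetilde\cA(c^i)$. Then there are an orbit of energy $E$ and times $t_1<t_2<\cdots$ such that the orbit lies in $U_i$ at time $t_i$. The gaps $t_{i+1}-t_i$ can be taken as large as we please.
\end{theo}

Here is a consequence that does not mention Aubry sets. It says that in a generic symmetric potential of any size, a particle can reverse its direction of travel any prescribed number of times.

\begin{cor}\label{CorMech}
Let $n\geq3$, $2\le r\le\infty$ and $T>0$. Let $e^1,\ldots,e^k$ be unit vectors orthogonal to the $x_1$-axis. For an open and dense set of $V$ in $\{V\in C^r_\sym(\T^n):\max V<E\}$, the system $\frac12\|y\|^2+V(x)$ has an orbit of energy $E$ and successive time intervals $I_1,\ldots,I_k$, each longer than $T$, such that
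$$
\frac1{|I_i|}\int_{I_i}\langle e^i,y(t)\rangle\,dt>\frac{E-\max V}{2\sqrt{2(E-\min V)}},\qquad i=1,\ldots,k.
$$
\end{cor}

The known proofs of generic diffusion rest on normally hyperbolic cylinders. In \emph{a priori} unstable systems the cylinder is part of the data \cite{CY,DLS,Tr}. In \eqref{EqHam} it is produced by a resonant normal form, whose leading term must dominate the remainder. This is where the cusp comes from. In the variational proofs the cylinder has two uses. It confines the Aubry sets, so that they have homoclinic orbits. It also orders them, which yields the H\"older parametrization of barrier functions that Cheng and Yan \cite{CY} use to split uncountably many separatrices at once. Under our hypotheses there need be no such cylinder, and both uses have to be replaced. The proof has three ingredients.

\begin{enumerate}
\item \emph{Confinement by two mirrors.} The reflection fixes the two tori $x_1=0$ and $x_1=\frac12$. An equatorial Aubry set can stretch from one to the other only if two coincidences occur. The mirrors must have the same minimal action, and leaving them must cost nothing. We show that a path of classes almost surely avoids this double coincidence. The argument does not distinguish between resonances of different multiplicities.

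\item \emph{Splitting by isolation.} A random potential makes it unlikely that many essentially different curves have almost minimal action. We use a variant of the isolation lemma of Mulmuley, Vazirani and Vazirani \cite{MVV}, and we use it twice. The first application shows that curves of polynomially bounded duration compute the Ma\~n\'e potential. It is a quantitative relative of the finiteness theorem of Bernard and Contreras \cite{BC}. The second shows that the minimal heteroclinic orbits have zero area, for all equatorial classes at once.

\item \emph{Connection through windows.} This is Arnold's mechanism in the variational form that goes back to Mather \cite{M93} and Bessi \cite{Bs}. For finitely many static classes it is due to Bernard \cite{Be}, in the time-periodic case. The use of a finite cover comes from \cite{F98,CP}. We give a direct proof on a fixed energy level.
\end{enumerate}

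Guardia and Kaloshin \cite{GK} asked whether diffusion holds for prevalent perturbations, rather than cusp-residual ones. Theorem \ref{ThmTonelli} gives such a result in the symmetric class. We do not prove the conjecture in a full ball without the symmetry. The obstacle is the first ingredient, since in general we cannot exclude a resonant Aubry set that fills the torus.

\begin{Opro}
Does Theorem \ref{ThmMain} hold without the symmetry, and for arbitrary points $y^i\in h^{-1}(E)$?
\end{Opro}

The plan of the paper is the following.
\begin{enumerate}
\item Section \ref{SMain} sets up the framework and deduces the theorems from three statements, one for each ingredient.
\item Section \ref{SMirror} locates the Aubry sets relative to the mirrors.
\item Section \ref{SGeneric} proves the genericity statement.
\item Section \ref{SVariation} constructs the diffusing orbits.
\end{enumerate}
Appendix \ref{AppMather} lists the standard facts (A1)--(A6) that we use.

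\section{Proof of the main theorems}\label{SMain}

\subsection{Conventions and notations}
We fix a symmetric Tonelli Hamiltonian $H$ with Lagrangian $L$. All potentials $V$ are symmetric and of class $C^2$. The objects below refer to $H+V$, and we omit $V$ from the notation. The action of a curve $\gamma$ in the class $c\in\R^n$ is
\begin{equation}\label{EqAction}
A_c(\gamma)=\int\big(L(\gamma,\dot\gamma)-V(\gamma)-\langle c,\dot\gamma\rangle+\al(c)\big)\,dt .
\end{equation}
We work on the double cover $\check M=(\R/2\Z)\times\T^{n-1}$, with the distance given by the maximum norm. For $x,x'\in\check M$ let $\Phi_c(x,x')$ be the infimum of $A_c$ over curves in $\check M$ from $x$ to $x'$, of any duration. Put
$$
D_c(x,x')=\Phi_c(x,x')+\Phi_c(x',x)\geq0 .
$$
The projected Aubry set in $\check M$ is the preimage of the one in $\T^n$, and we write $\cA(c)$ for both. The \emph{static classes} are the classes of the relation $D_c=0$ on $\cA(c)\subset\check M$. For $z_0,z_1\in\cA(c)$ we set
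$$
K(c,z_0,z_1)=\{x\in\check M:\ \Phi_c(z_0,x)+\Phi_c(x,z_1)=\Phi_c(z_0,z_1)\}.
$$
This compact set carries the minimal heteroclinic orbits from $z_0$ to $z_1$.

\subsection{The choice of the paths}\label{SSPaths}
Let $\Pi=\{c\in\R^n:c_1=0\}$. The function $\al$ is convex and $\al(Rc)=\al(c)$, so $\al$ attains its minimum on $\Pi$. A \emph{sector} with apex $c^0$ is a set
$$
\Gamma=\{c^0+\lambda e(s):\ \lambda>0,\ 0\leq s\leq1\}.
$$
Here $c^0\in\Pi$ is a rational point, and $e(s)$ is an affine parametrization of a segment in $\Pi\setminus\{0\}$ with rational endpoints. There are countably many sectors.

If $E>\min\al$, some rational $c^0\in\Pi$ has $\al(c^0)<E$. Radial projection from $c^0$ is then a homeomorphism from $Z$ to the sphere $S^{n-2}$. Since $n\geq3$, the union of the arcs $\Gamma\cap Z$, over all sectors with apex $c^0$, is connected and dense in $Z$.

\subsection{The abstract variational framework}

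\begin{defi}
A class $c\in\Pi$ is \emph{walled} if $\cA(c)\subset\T^n$ is disjoint from some torus $\{x_1=\mathrm{const}\}$.
\end{defi}

\begin{defi}
A potential $V$ is \emph{regular} if the following conditions hold.
\begin{enumerate}
\item[(R1)] Every $c\in\Pi$ has finitely many static classes.
\item[(R2)] The function $\Phi_c(x,x')$ is continuous on $\Pi\times\check M\times\check M$.
\item[(R3)] For all $c\in\Pi$ and $z_0,z_1\in\cA(c)$, the set $K(c,z_0,z_1)\setminus\cA(c)$ has zero two-dimensional Hausdorff measure.
\end{enumerate}
\end{defi}

A connected set of walled classes serves as our transition chain. The next theorem is proved in Section \ref{SVariation}.

\begin{theo}\label{ThmConnect}
Let $V$ be regular and $E>\min\al$. Let $\cC\subset Z$ be a connected set of walled classes. Then the conclusion of Theorem \ref{ThmTonelli} holds for all sequences $c^i$ in the closure of $\cC$.
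\end{theo}

\subsection{Existence of the transition chain}
The following two propositions are proved in Sections \ref{SMirror} and \ref{SGeneric}.

\begin{pro}\label{PropWall}
Fix a potential $V$, a number $E$ and a sector $\Gamma$ with apex $c^0$. For Lebesgue almost every $(a,b)\in\R^2$, the potential
$$
V_{a,b}=V+a\cos^2(\pi x_1)-b\sin^2(2\pi x_1)
$$
has the following property.
\begin{enumerate}
\item[$(\mathrm W_\Gamma)$] If $\al(c^0)<E$ and $c\in\Gamma\cap Z$, then $\cA(c)$ either misses one of the tori $\{x_1=0\}$, $\{x_1=\frac12\}$, or is contained in their union.
\end{enumerate}
\end{pro}

In both alternatives the class $c$ is walled.

\begin{pro}\label{PropRegular}
There is a random function $V^*$, with values in a compact subset of $C^\infty_\sym(\T^n)$, such that for every potential $V_0$ the potential $V_0+V^*$ is almost surely regular.
\end{pro}

\begin{proof}[Proof of Theorem \ref{ThmTonelli}]
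Let $\nu$ be the law of $(V^*)_{a,b}$, where $(a,b)$ is uniform in $[0,1]^2$ and independent of $V^*$. Fix $V_0$. Conditioning on $(a,b)$, we see from Proposition \ref{PropRegular} that $V_0+V$ is regular for $\nu$-almost all $V$.

By (A3), the relation $x\in\cA(c)$ defines the zero set of an upper semi-continuous function of $(V,c,x)$, hence a Borel set. The potentials that violate $(\mathrm W_\Gamma)$ form a projection of a Borel set, which is universally measurable. We may therefore condition on $V^*$ and apply Proposition \ref{PropWall}. Almost surely, $(\mathrm W_\Gamma)$ holds for all sectors.

If $E>\min\al$, Section \ref{SSPaths} now gives a connected set of walled classes that is dense in $Z$. Theorem \ref{ThmConnect} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Unless $P$ is a potential, extend it to a symmetric function with support in a fixed compact set and with $C^2$ norm $O(\eps_0)$. For small $\eps_0$ the Hamiltonian $h+P$ is Tonelli, and its level $E$ is regular and lies in the interior of $\T^n\times\Omega$. An orbit segment of energy $E$ that visits given open balls then persists, with the same energy, under small changes of $P$. This proves openness.

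We have $|\al-h|\leq\sup|P|$. So every point $y'$ of the equator of $h$ is close to a class $c\in Z$, uniformly as $\eps_0\to0$. By (A6) and compactness, we can choose $\eps_0$ so that $\widetilde\cA(c)\subset\T^n\times B_\varrho(y')$ for all such pairs and all $P$ in the ball. Theorem \ref{ThmTonelli}, applied to $h+P$, gives arbitrarily $C^r$-small symmetric potentials $V$ for which $h+P+V$ has the required orbit. This proves density in both function spaces.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorMech}]
Openness is proved as above. For density, let $V$ satisfy the conclusion of Theorem \ref{ThmTonelli}. Since $\al(0)=\max V<E$, there is $\lambda>0$ with $c=\lambda e^i\in Z$, and $\frac12\lambda^2+\min V\leq E$. For a $c$-static curve $\gamma$ on $[0,t]$ we have
$$
\lambda\int_0^t\langle e^i,\dot\gamma\rangle=(E-\max V)\,t+A_0(\gamma)-A_c(\gamma)\geq(E-\max V)\,t-C .
$$
Fix a large $t>T$. The initial conditions whose orbits satisfy the inequality of the corollary on $[0,t]$ then form a neighborhood $U_i$ of $\widetilde\cA(c)$. Apply Theorem \ref{ThmTonelli} to these neighborhoods.
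\end{proof}

\section{Aubry sets and the two mirrors}\label{SMirror}

In this section we prove Proposition \ref{PropWall}. The fixed set of $R$ in $\T^n$ consists of the mirrors $\Sigma_0=\{x_1=0\}$ and $\Sigma_1=\{x_1=\frac12\}$. The restriction of $L-V$ to $T\Sigma_i$ is a Tonelli Lagrangian. We denote its $\al$-function by $\al_i:\Pi\to\R$.

\begin{lem}\label{LmMirror}
For $c\in\Pi$ we have $\al_i(c)\leq\al(c)$. Equality holds if $\cA(c)$ meets $\Sigma_i$.
\end{lem}

\begin{proof}
The inequality follows from (A1), because a closed curve in $\Sigma_i$ is a closed curve in $\T^n$.

Let $\gamma$ be a static curve with $\gamma(0)\in\Sigma_i$. Since $Rc=c$, the curve $R\gamma$ is also static, and it passes through the same point. Hence $R\gamma=\gamma$ by (A3), and $\gamma$ stays in $\Sigma_i$. Every curve in $\Sigma_i$ of duration $t$ satisfies $A_c\geq(\al(c)-\al_i(c))t-C$. The action of $\gamma|_{[0,t]}$ is bounded, so $\al_i(c)=\al(c)$.
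\end{proof}

\begin{lem}\label{LmPenalty}
Let $b'<b$. If $\al(c)$ has the same value for $V_{a,b'}$ and for $V_{a,b}$, then the Aubry set $\cA(c)$ of $V_{a,b}$ is contained in $\Sigma_0\cup\Sigma_1$.
\end{lem}

\begin{proof}
Use primes for the objects of $V_{a,b'}$, and let $\psi=\sin^2(2\pi x_1)$. By hypothesis $A_c(\gamma)=A'_c(\gamma)+(b-b')\int\psi(\gamma)\,dt$ for every curve, so $\Phi_c\geq\Phi'_c$. If $\gamma:[0,1]\to\check M$ is static for $V_{a,b}$, then
$$
0=A_c(\gamma)+\Phi_c(\gamma(1),\gamma(0))\geq D'_c(\gamma(0),\gamma(1))+(b-b')\int_0^1\psi(\gamma)\,dt .
$$
Both terms on the right are nonnegative. Thus $\psi$ vanishes along $\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropWall}]
Let $\al_0,\al_1$ be the functions of the mirrors for $V$. For $V_{a,b}$ they become $\al_0+a$ and $\al_1$. We may assume $\al_1(c^0)<E$, since otherwise $\al(c^0)\geq E$ for all $(a,b)$.

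The set $\{\al_1\leq E\}$ is a compact convex body in $\Pi$ with $c^0$ in its interior. So the ray from $c^0$ in the direction $e(s)$ meets $\{\al_1=E\}$ at a single point $c(s)$, which is a Lipschitz function of $s$. The function
$$
g(s)=E-\al_0(c(s)),\qquad 0\leq s\leq1,
$$
is Lipschitz and does not depend on $(a,b)$. By Banach's indicatrix formula,
$$
\int_\R\#g^{-1}(a)\,da=\int_0^1|g'(s)|\,ds<\infty .
$$
Hence $g^{-1}(a)$ is finite for almost every $a$. Fix such an $a$.

Suppose that $c\in\Gamma$ violates $(\mathrm W_\Gamma)$ for $V_{a,b}$. Then $\cA(c)$ meets both mirrors, and Lemma \ref{LmMirror} gives $\al_0(c)+a=\al_1(c)=E$. So $c$ belongs to the finite set $\{c(s):g(s)=a\}$, which does not depend on $b$.

A given class violates $(\mathrm W_\Gamma)$ for at most one $b$. Indeed, if it did so for $b'<b$, then $\al(c)=E$ for both values. By Lemma \ref{LmPenalty} its Aubry set for $b$ would lie in the mirrors, which is no violation. Thus only finitely many $b$ are excluded. The excluded set of pairs $(a,b)$ is measurable, as noted in Section \ref{SMain}, so it is null by Fubini's theorem.
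\end{proof}

\section{The proof of genericity}\label{SGeneric}

In this section we prove Proposition \ref{PropRegular}.

\subsection{An isolation lemma}
Let $X$ be a set, and let $v_1,\ldots,v_I:X\to[0,\infty)$ be bounded functions. We call $\xi_0,\ldots,\xi_m\in X$ \emph{$\eta$-independent} if there are indices $i_0,\ldots,i_m$ such that
$$
v_{i_l}(\xi_l)\geq\eta>0\ \text{ for all }l,\qquad v_{i_l}(\xi_{l'})=0\ \text{ for }l\neq l'.
$$

\begin{lem}\label{LmIsolation}
Let $F:X\to\R$ be bounded below, and let $F_a=F-\sum a_iv_i$, with $a$ uniformly distributed in $[0,\sigma]^I$. The probability that there are $\eta$-independent $\xi_0,\ldots,\xi_m$ with $F_a(\xi_l)<\inf F_a+\tau$ for all $l$ is at most $(2I\tau/\eta\sigma)^m$.
\end{lem}

\begin{proof}
Fix the distinct indices $i_1,\ldots,i_m$, and condition on all other coordinates of $a$. Let $G_0$ be the infimum of $F_a$ on the set where $v_{i_1},\ldots,v_{i_m}$ all vanish. For $l\geq1$, let $G_l$ be the infimum on the set where $v_{i_l}\geq\eta$ and the other $m-1$ functions vanish. We may assume that these sets are nonempty.

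The number $G_0$ does not depend on $a_{i_1},\ldots,a_{i_m}$. The number $G_l$ depends only on $a_{i_l}$, and it decreases in this variable at a rate at least $\eta$. On the event in question, $|G_l-G_0|<\tau$ for each $l$. This confines each $a_{i_l}$ to an interval of length $2\tau/\eta$. It remains to sum over at most $I^m$ choices of indices.
\end{proof}

The bound does not depend on the size of $X$. The event is open in $(F,a)$, so no question of measurability arises when $F$ is itself random.

\begin{lem}\label{LmTuran}
Suppose that $v_{i_l}(\xi_l)\geq\eta$ for $l=1,\ldots,N$, and that $v_{i_l}(\xi_{l'})>0$ for at most $qN$ pairs $(l,l')$. Then the $\xi_l$ contain an $\eta$-independent family with at least $N/2q$ members.
\end{lem}

\begin{proof}
Join $l\neq l'$ by an edge if $(l,l')$ or $(l',l)$ is such a pair. This graph has average degree at most $2q-2$. By Tur\'an's theorem it has an independent set of size at least $N/(2q-1)$.
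\end{proof}

\subsection{The random potentials}
Fix an integer $j\geq2$. Until Section \ref{SSAssemble} we consider only classes $c\in\Pi$ with $|c|\leq j$ and potentials with $\sup|V|\leq j$. Constants $C$ depend only on $H$ and $j$.

The integrand of \eqref{EqAction} is at most $C$ for $|\dot\gamma|\leq1$. For every $\Lambda$ it is at least $\Lambda|\dot\gamma|-C_\Lambda$. Consequently
\begin{equation}\label{EqBounds}
|\Phi_c(x,x')|\leq C\,\mathrm{dist}(x,x')\leq C_0,\qquad
\mathrm{length}(\gamma)\leq A_c(\gamma)+C\cdot\mathrm{duration}(\gamma).
\end{equation}
In particular every curve has action at least $-C_0$, and every subarc of $\gamma$ has action at most $A_c(\gamma)+2C_0$. The function $\al$ is $C$-Lipschitz on the classes considered.

Let $\varphi\geq0$ be a smooth function supported in $[-1,1]^n$, even in $x_1$, whose integer translates sum to $1$. Let $s$ be the reciprocal of a large integer. For each $R$-orbit $i$ in the grid $(s\Z/\Z)^n$ put $\varphi^s_i(x)=\sum_{p\in i}\varphi((x-p)/s)$. These functions form a symmetric partition of unity on $\T^n$ with at most $s^{-n}$ members. In $\check M$, the support of each is covered by four cubes of side $2s$. At every point one of them is at least $2^{-n}$. Define
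$$
W_s=\sum_ia_i\varphi^s_i,\qquad a_i\text{ independent and uniform in }[0,s^{j+1}].
$$
Then $0\leq W_s\leq1$ and $\|W_s\|_{C^j}\leq Cs$. Lemma \ref{LmIsolation} will be applied to sets of curves, with $v_i(\gamma)=\int\varphi^s_i(\gamma)\,dt$.

\subsection{Reduction to finite time}
For a small scale $\dt$, also the reciprocal of an integer, put
$$
T=\dt^{-N_0},\qquad N_0=(n+1)(2n+j+1)+1,\qquad m_0=8(n+2).
$$
We consider the following property of a potential.
\begin{enumerate}
\item[$(\mathrm S_\dt)$] For every $c$, among any $m_0$ curves in $\check M$ of duration $T$ and action $A_c\leq C_0+1$, there are two whose images are at distance at most $2\dt$.
\end{enumerate}

\begin{lem}\label{LmSeparation}
If $\sup|V_0|\leq j-1$, then $V_0+W_\dt$ satisfies $(\mathrm S_\dt)$ with probability at least $1-C\dt$.
\end{lem}

\begin{proof}
Suppose that $m_0$ curves violate $(\mathrm S_\dt)$ for a class $c$. Each of them has $v_i\geq T\dt^n$ for some $i$, because $\sum_iv_i=T$. A cube of side $2\dt$ meets at most one of the curves, so each $v_i$ is positive on at most four of them. By Lemma \ref{LmTuran}, $n+2$ of the curves are $T\dt^n$-independent.

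Choose in advance a $1/T$-net of at most $CT^n$ classes, and let $c^\flat$ be a point of the net nearest to $c$. By \eqref{EqBounds} our curves have $A_{c^\flat}\leq C$, while all curves have $A_{c^\flat}\geq-C_0$. Hence they minimize $\int(L-V_0-W_\dt-\langle c^\flat,\dot\gamma\rangle)\,dt$ among curves of duration $T$, up to an error less than $C$.

Apply Lemma \ref{LmIsolation} with $m=n+1$ at each point of the net. The total probability is at most
$$
CT^n\Big(\frac{\dt^{-n}}{T\dt^n\,\dt^{j+1}}\Big)^{n+1}=C\dt.\qedhere
$$
\end{proof}

The next lemma is a quantitative form of an argument used by Cheng \cite[Section 2]{C12} to prove continuity of barrier functions.

\begin{lem}\label{LmShorten}
Assume $(\mathrm S_\dt)$. For every $c$, any $x,x'\in\check M$ are joined by a curve of duration at most $CT$ and action at most $\Phi_c(x,x')+C\dt$. Consequently
\begin{equation}\label{EqModulus}
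|\Phi_c-\Phi_{c'}|\leq C\dt+CT|c-c'| .
\end{equation}
\end{lem}

\begin{proof}
Take a curve from $x$ to $x'$ of action at most $\Phi_c(x,x')+\dt$. Cut it into consecutive blocks of duration $T$ and a shorter remainder. Each block is minimizing up to $\dt$, so it has action at most $C_0+1$.

Set $l_1=1$. Given $l_p$, let $l_p'\geq l_p$ be the last block at distance at most $2\dt$ from block $l_p$, and set $l_{p+1}=l_p'+1$. Continue until the blocks are exhausted. The blocks $l_1,l_2,\ldots$ are pairwise more than $2\dt$ apart, so there are fewer than $m_0$ of them.

Whenever $l_p'>l_p$, choose points of the blocks $l_p$ and $l_p'$ at distance at most $2\dt$. Replace the arc between them by a segment of unit speed. By \eqref{EqBounds} the removed arc has action at least $-C\dt$, and the segment has action at most $C\dt$. There are fewer than $m_0$ replacements, and parts of at most $2m_0$ blocks survive. This gives the required curve.

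Its length is at most $CT$. Evaluating $A_{c'}$ on it, and then exchanging $c$ and $c'$, we obtain \eqref{EqModulus}.
\end{proof}

\subsection{The size of the heteroclinic set}
Let $\ell_c(x)$ be the infimum of $A_c$ over closed curves in $\check M$ through $x$ of duration at least $1$. This function is $C$-Lipschitz, and by (A3) it vanishes exactly on $\cA(c)$. It is invariant under the deck transformation. Since $c\in\Pi$, it is also invariant under $R$.

\begin{lem}\label{LmCover}
There is a constant $C_1$ such that the following holds for all small $s$. Let $\sup|V_0|\leq j-2$, and let $W_s$ and $W_\dt$ be independent. With probability at least $1-C(s)\dt$, the potential $V=V_0+W_s+W_\dt$ satisfies $(\mathrm S_\dt)$ and the following property.
\begin{enumerate}
\item[$(\mathrm K_s)$] For all $c$ and all $z_0,z_1\in\cA(c)$, the set $K(c,z_0,z_1)\cap\{\ell_c\geq1/j\}$ is covered by $C_1/s$ cubes of side $2s$.
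\end{enumerate}
Here $C_1$ does not depend on $s,\dt,V_0$, and $C(s)$ does not depend on $\dt,V_0$.
\end{lem}

\begin{proof}
\emph{Step 1: finitely many variational problems.} Choose a net of points $p=(c^\flat,E^\flat,z_0^\flat,z_1^\flat)$. It has mesh $\dt/T$ in the class and in the bounded range of possible values of $\al$, and mesh $\dt$ in $\check M\times\check M$. It has at most $C(T/\dt)^{3n}$ points. Let $X_p$ be the set of curves from $z_0^\flat$ to $z_1^\flat$ of duration at most $C_2T$, where $C_2$ is fixed in Step 2. On $X_p$ define
$$
F_p(\gamma)=\int\big(L-V-\langle c^\flat,\dot\gamma\rangle+E^\flat\big)\,dt .
$$

\emph{Step 2: almost minimizers.} Assume $(\mathrm S_\dt)$. Fix $c,z_0,z_1$, let $p$ be a net point nearest to $(c,\al(c),z_0,z_1)$, and write $K'=K(c,z_0,z_1)\cap\{\ell_c\geq1/j\}$. For $x\in K'$, join $z_0$ to $x$ and $x$ to $z_1$ by the curves of Lemma \ref{LmShorten}. Add short segments from $z_0^\flat$ and to $z_1^\flat$. For a suitable $C_2$ this gives a curve $\gamma_x\in X_p$ with
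$$
A_c(\gamma_x)\leq\Phi_c(z_0^\flat,z_1^\flat)+C\dt .
$$
If a curve in $X_p$ has $A_c\leq C$ or $F_p\leq C$, then its length is at most $CT$, and so $|F_p-A_c|\leq C\dt$ on it. Hence
\begin{equation}\label{EqAlmost}
F_p(\gamma_x)<\inf_{X_p}F_p+C_3\dt .
\end{equation}

\emph{Step 3: the cells met by $\gamma_x$.} From now on $v_i$ refers to the partition of scale $s$. Choose $i(x)$ with $\varphi^s_{i(x)}(x)\geq2^{-n}$. For small $s$, the whole support of $\varphi^s_{i(x)}$ lies in $Q=\{\ell_c\geq1/2j\}$. This uses the Lipschitz bound and both invariances of $\ell_c$.

The curve $\gamma_x$ goes from $x$ to $z_1\notin Q$. So it contains an arc of length at least $s/C$ on which $\varphi^s_{i(x)}\geq2^{-n-1}$. The duration $t$ of this arc satisfies $\Lambda s/C-C_\Lambda t\leq C$ for every $\Lambda$. Taking $\Lambda$ large in terms of $s$, we obtain
$$
v_{i(x)}(\gamma_x)\geq\eta(s)>0,
$$
with $\eta(s)$ independent of $\dt$.

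We claim that $\gamma_x$ meets the supports of at most $C_4/s$ of the functions $\varphi^s_{i(x')}$, $x'\in K'$. Divide $\check M$ into boundedly many cubes of a small size depending only on $H$ and $j$. An arc of duration at least $1$ with both ends in $Q$ and in the same cube has action at least $1/4j$. Indeed, it can be closed up at a cost of at most $1/4j$. The action of $\gamma_x$ is bounded, and its initial and final arcs have action at least $-C_0$. So any $1$-separated set of times at which $\gamma_x$ lies in $Q$ has at most $C$ elements. All such times are therefore covered by $C$ intervals of length $2$. On each interval the curve has length at most $C$ by \eqref{EqBounds}, so it meets at most $C/s$ supports. The claim follows.

\emph{Step 4: isolation.} Put $m=3n(N_0+1)+1$, which does not depend on $s$ or $\dt$. Condition on $W_\dt$ and apply Lemma \ref{LmIsolation} to the coefficients of $W_s$, at each net point. Outside an event of probability at most
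$$
C(T/\dt)^{3n}\Big(\frac{2s^{-n}C_3\dt}{\eta(s)s^{j+1}}\Big)^m=C(s)\dt,
$$
no $X_p$ contains $m+1$ curves that are $\eta(s)$-independent and satisfy \eqref{EqAlmost}. Conditioning instead on $W_s$, Lemma \ref{LmSeparation} shows that $(\mathrm S_\dt)$ fails with probability at most $C\dt$.

Suppose that neither exception occurs. Choose one $x\in K'$ for each distinct index $i(x)$. By Step 3 and Lemma \ref{LmTuran}, there are fewer than $2(m+1)C_4/s$ such indices. The supports of the corresponding functions cover $K'$, which proves $(\mathrm K_s)$.
\end{proof}

\subsection{Proof of Proposition \ref{PropRegular}}\label{SSAssemble}
For each $j\geq2$ we choose $s_j$ and then $\dt_j\leq s_j$, with the constants belonging to $j$, so that:
\begin{enumerate}
\item $C_1s_j\leq1/j$, and the term $C\dt_j$ in \eqref{EqModulus} is at most $1/j$;
\item $W_{s_j}$ and $W_{\dt_j}$ have $C^j$ norm at most $2^{-j}$, and $s_j\leq1/j$;
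\item the exceptional probability in Lemma \ref{LmCover} is at most $2^{-j}$.
\end{enumerate}
Let $V^*=\sum_j(W_{s_j}+W_{\dt_j})$, with all terms independent. By (2), $V^*$ takes values in a compact subset of $C^\infty_\sym(\T^n)$.

Fix $V_0$. For large $j$, Lemma \ref{LmCover} applies to the $j$-th pair of terms, conditionally on all the others. By the Borel--Cantelli lemma, $V_0+V^*$ almost surely satisfies $(\mathrm S_{\dt_j})$ and $(\mathrm K_{s_j})$ for all large $j$. We check that it is then regular.

Distinct static classes are disjoint compact sets, and each contains static curves of every duration, with action at most $C_0$. Since $\dt_j\to0$, no class $c$ can have $m_0$ static classes. This gives (R1). Condition (R2) follows from \eqref{EqModulus}, \eqref{EqBounds} and the triangle inequality. Finally, let $\kappa>0$. For all large $j$ the set $K(c,z_0,z_1)\cap\{\ell_c\geq\kappa\}$ is covered by cubes whose squared diameters sum to at most $4C_1s_j\leq4/j$. So it has zero two-dimensional measure. Letting $\kappa\to0$ gives (R3).\qed

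\section{Variational construction of diffusion orbits}\label{SVariation}

In this section we prove Theorem \ref{ThmConnect}. We fix a regular $V$ and $E>\min\al$, and we write $L$ for $L-V$. All classes belong to $Z$. Functions on $\check M$ are lifted to $\R^n$ when convenient.

\begin{defi}
Let $U$ be a relatively open subset of the energy level $E$ in $T^*\check M$. We say that $U$ \emph{reaches} a static class $S$ of $c$ if some orbit starting in $U$ is $c$-semi-static from some time on and is asymptotic to $S$. We say that $U$ \emph{reaches} $c$ if it reaches some static class of $c$.
\end{defi}

\subsection{Windows}
Let $z\in\cA(c)$ and $z'\in\cA(c')$, and define on $\R^n$
$$
J_z(x)=\Phi_c(z,x)+\langle c-c',x\rangle+\Phi_{c'}(x,z').
$$
A \emph{broken orbit} through $x$ is a curve $\gamma:\R\to\R^n$ with $\gamma(0)=x$ that is calibrated by $\Phi_c(z,\cdot)$ for $t\leq0$ and by $-\Phi_{c'}(\cdot,z')$ for $t\geq0$.

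\begin{defi}
A compact set $B\subset\R^n$ is a \emph{window} for $(c,z;c',z')$ if every broken orbit through a minimum point of $J_z|_B$ meets the interior of $B$ at some time in $[-1,1]$.
\end{defi}

\begin{lem}\label{LmOpen}
A window for $(c,z;c',z')$ is a window for all sufficiently close data of the same kind.
\end{lem}

\begin{proof}
Take a convergent sequence of data. By (R2) the functions $J_z$ converge uniformly on $B$. Calibrated curves have energy $E$, hence bounded speed. So any sequence of broken orbits through minimum points has a subsequence that converges locally uniformly to a broken orbit through a minimum point for the limit data. The limit meets the interior of $B$ during $[-1,1]$, and so do all curves close to it.
\end{proof}

\begin{lem}\label{LmWindow}
Let $z_0,z_1$ lie in different static classes of $c$, and let $K=K(c,z_0,z_1)$. Let $\theta>0$ be the least value of $D_c(z_0,\cdot)$ on the static classes not containing $z_0$. There is a window $B$ for $(c,z_0;c,z_1)$ that meets $K$ and on which $0<D_c(z_0,\cdot)<\theta$.
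\end{lem}

\begin{proof}
Take curves from $z_0$ to $z_1$ whose actions tend to $\Phi_c(z_0,z_1)$. Each contains a point where $D_c(z_0,\cdot)=\theta/2$. A limit $x^*$ of these points lies in $K$, and it is not in $\cA(c)$.

Let $\gamma$ be a broken orbit through a point of $K$. By the triangle inequality, $\gamma$ lies in $K$ and is calibrated by $-\Phi_c(\cdot,z_1)$ on all of $\R$. By (A2) it is smooth, and its velocity $X(x)$ at $x\in K$ depends only on $x$. Limits of such curves are again such curves, so $X$ is continuous on $K$. By (A5) it does not vanish.

Choose affine coordinates $(u,w)\in\R\times\R^{n-1}$ centered at a lift of $x^*$, with $X(x^*)=\partial/\partial u$. Fix a small neighborhood $O$ of the origin in which $0<D_c(z_0,\cdot)<\theta$ and $du(X)>0$. The map $(u,w)\mapsto(u,\|w\|)$ is Lipschitz, so by (R3) it sends $K\cap O$ to a null subset of $\R^2$. Choose small numbers $0<u_0<\rho$ with $(u_0,\rho)$ outside this subset. Since $K$ is closed, for small $\eta$ it misses the lateral boundary $\|w\|=\rho$ of the cylinder
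$$
B=\{|u-u_0|\leq\eta,\ \|w\|\leq\rho\}\subset O .
$$
The orbit through $x^*$ is tangent to the $u$-axis, so it meets $B$. Hence the minimum points of $J_{z_0}|_B$ are exactly the points of $K\cap B$. At such a point $\|w\|<\rho$ and $du(X)>0$. So the orbit through it lies in the interior of $B$ just before or just after time $0$.
\end{proof}

\subsection{Local connecting orbits}
Fix $c,c',z'$ and $B$, and let $m(z)=\min_BJ_z$ for $z\in\cA(c)$. By the triangle inequality,
\begin{equation}\label{EqOrder}
m(z)\leq\Phi_c(z,\bar z)+m(\bar z)\qquad\text{for all }z,\bar z\in\cA(c).
\end{equation}
The right side depends on $\bar z$ only through its static class. We call $z$ \emph{strict} if equality holds only for $\bar z$ in the static class of $z$.

\begin{lem}\label{LmGlue}
Let $B$ be a window for $(c,z;c',z')$, and let $z$ be strict. If $U$ reaches the static class $S$ of $z$, then $U$ reaches a static class $S'$ of $c'$. Moreover, $S'$ can be chosen so that, for some minimum point $x$ of $J_z|_B$,
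\begin{equation}\label{EqBetween}
\Phi_{c'}(x,z^*)+\Phi_{c'}(z^*,z')=\Phi_{c'}(x,z')\qquad\text{for }z^*\in S'.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: the starting point.} Let $\xi$ be the projection of an orbit from $U$ that is eventually semi-static and asymptotic to $S$. By (A4), its semi-static part is calibrated by $-\Phi_c(\cdot,z)$. By (R1), inequality \eqref{EqOrder} holds with a margin $\mu>0$ for all $\bar z\notin S$. Choose $t_0$ in the interior of the semi-static part so that $q=\xi(t_0)$ satisfies $D_c(q,z)<\mu$. Since $\Phi_c(q,\bar z)\geq\Phi_c(z,\bar z)-\Phi_c(z,q)$, we get
\begin{equation}\label{EqStrict}
\Phi_c(q,\bar z)+m(\bar z)>\Phi_c(q,z)+m(z)\qquad\text{for }\bar z\in\cA(c)\setminus S .
\end{equation}

\emph{Step 2: the variational problem.} Let $x^0$ be a minimum point of $J_z|_B$. By (A3) we can insert long loops of small action at $z$. So there are curves from $q$ to $x^0$ whose durations tend to infinity and whose actions tend to $\Phi_c(q,z)+\Phi_c(z,x^0)$. Lift them to $\R^n$ so that they end at $x^0$, and let $q_k$ be their starting points. By (A5), $|q_k|\to\infty$.

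Let $d$ be the free-time action of (A5), and let $f(x)=\Phi_{c'}(x,z')-\langle c',x\rangle$. Note that $f(x)\leq d(x,x')+f(x')$ for all $x,x'$. Let $x_k$ minimize on $B$ the function
$$
J^k(x)=\langle c,q_k\rangle+d(q_k,x)+f(x).
$$
Evaluation at $x^0$ gives
\begin{equation}\label{EqUpper}
\limsup_k J^k(x_k)\leq\Phi_c(q,z)+m(z).
\end{equation}
Let $\beta_k$ be an orbit segment that realizes $d(q_k,x_k)$. Continue it by a forward ray calibrated by $-\Phi_{c'}(\cdot,z')$, and call the whole curve $\gamma_k$, with $\gamma_k(0)=x_k$. Then
$$
J^k(x_k)=A_c(\beta_k)+\langle c-c',x_k\rangle+\Phi_{c'}(x_k,z').
$$

\emph{Step 3: the limit.} The curves $\beta_k$ have bounded action $A_c$, and their durations tend to infinity. By (A4) we can pass to a subsequence for which a point in the middle third of $\beta_k$ converges in $\check M$ to some $\bar z\in\cA(c)$. We may also assume that $x_k\to x$ and $\gamma_k\to\gamma$ locally uniformly. Finally, we may assume that the initial velocities of the $\beta_k$ converge to that of an orbit $\beta$ starting at $q$.

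Splitting $\beta_k$ at the chosen point, we find
$$
\liminf_kJ^k(x_k)\geq\Phi_c(q,\bar z)+J_{\bar z}(x)\geq\Phi_c(q,\bar z)+m(\bar z).
$$
By \eqref{EqStrict} and \eqref{EqUpper}, $\bar z\in S$ and both inequalities are equalities. So $x$ minimizes $J_{\bar z}|_B$, and the actions of the two parts of $\beta_k$ tend to $\Phi_c(q,\bar z)$ and $\Phi_c(\bar z,x)$. It follows that $\beta$ is calibrated by $-\Phi_c(\cdot,\bar z)$, and that $\gamma|_{(-\infty,0]}$ is calibrated by $\Phi_c(\bar z,\cdot)$. Replacing $\bar z$ by $z$ changes these functions only by constants. Thus $\gamma$ is a broken orbit through a minimum point of $J_z|_B$, and $\beta(t)=\xi(t_0+t)$ by (A2).

\emph{Step 4: $\gamma_k$ is an orbit.} Since $B$ is a window, $\gamma_k$ meets the interior of $B$ during $[-1,1]$ for large $k$. Let $\zeta:[-2,2]\to\R^n$ be uniformly close to $\gamma_k|_{[-2,2]}$ and have the same endpoints. Then $\zeta$ passes through some $x'\in B$, and
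$$
J^k(x_k)\leq J^k(x')\leq\langle c,q_k\rangle+d(q_k,\gamma_k(-2))+\int_{-2}^2\big(L(\zeta,\dot\zeta)+E\big)\,dt+f(\gamma_k(2)).
$$
The two ends of this chain are equal for $\zeta=\gamma_k$. So $\gamma_k$ locally minimizes the action, and it has no corner at $0$. It is therefore an orbit of energy $E$.

The initial condition of $\gamma_k$ converges in $T^*\check M$ to that of $\xi$ at time $t_0$. Since $U$ is open, for large $k$ the orbit $\gamma_k$, extended backward by the time $t_0$, starts in $U$. Its forward half is $c'$-semi-static and asymptotic to a static class $S'$. By (R1) we may assume that $S'$ does not depend on $k$. The calibration of this half gives \eqref{EqBetween} at $x_k$, and hence at $x$.
\end{proof}

\begin{lem}\label{LmAllClasses}
If $U$ reaches $c$, then $U$ reaches every static class of $c$.
\end{lem}

\begin{proof}
Fix a static class $S_1$ and $z_1\in S_1$. For distinct static classes $S\ni z$ and $S'\ni z^*$, write $S\prec S'$ if
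$$
\Phi_c(z,z^*)+\Phi_c(z^*,z_1)=\Phi_c(z,z_1).
$$
This is a strict partial order on a finite set. It is enough to show that if $U$ reaches $S_0\neq S_1$, then $U$ reaches some $S'\succ S_0$.

Take $z_0\in S_0$ and the window $B$ of Lemma \ref{LmWindow}. We check that $z_0$ is strict. Suppose that equality holds in \eqref{EqOrder} for $z_0$ and $\bar z$, and let $x$ minimize $J_{\bar z}|_B$. Then $\Phi_c(z_0,\bar z)+\Phi_c(\bar z,x)=\Phi_c(z_0,x)$. Hence $D_c(z_0,\bar z)\leq D_c(z_0,x)<\theta$, and $\bar z\in S_0$.

Lemma \ref{LmGlue} now gives a class $S'\ni z^*$ reached by $U$, and a point $x\in K\cap B$ with
$$
\Phi_c(z_0,x)+\Phi_c(x,z^*)+\Phi_c(z^*,z_1)=\Phi_c(z_0,z_1).
$$
If $S'=S_0$, then taking $z^*=z_0$ gives $D_c(z_0,x)=0$, which is false on $B$. So $S'\neq S_0$, and the triangle inequality gives $S_0\prec S'$.
\end{proof}

\begin{pro}\label{PropLocal}
Every walled class $c^*\in Z$ has a neighborhood $N$ in $Z$ such that, for all $c,c'\in N$, every open set that reaches $c$ also reaches $c'$.
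\end{pro}

\begin{proof}
We first show that a point $z\in\cA(c^*)\subset\check M$ and its deck translate lie in different static classes. Otherwise there would be closed curves through both points with actions tending to $0$. They cross the preimage of the wall. A limit $x$ of crossing points has $D_{c^*}(z,x)=0$, so $x\in\cA(c^*)$ by (A3). This contradicts the definition of a wall.

Suppose that the proposition fails. Then there are $c_k,c_k'\to c^*$ and open sets $U_k$ that reach $c_k$ but not $c_k'$. Choose $z_k\in\cA(c_k)$ and $z_k'\in\cA(c_k')$, and pass to a subsequence along which they converge to $z_0$ and $z_1$. By (R2), limits of static curves are static, so $z_0,z_1\in\cA(c^*)$. After a deck translation of the $z_k'$, we may assume that $z_0$ and $z_1$ lie in different static classes. Lemmas \ref{LmWindow} and \ref{LmOpen} give a set $B$ that is a window for $(c_k,z_k;c_k',z_k')$ for all large $k$. We fix such a $k$ and drop it from the notation.

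Equality in \eqref{EqOrder} defines a partial order on the finitely many static classes of $c$. Choose $\bar z$ in a maximal class above that of $z$. Then $\bar z$ is strict, and $m(z)=\Phi_c(z,\bar z)+m(\bar z)$. So every minimum point $x$ of $J_{\bar z}|_B$ is a minimum point of $J_z|_B$, and it satisfies $\Phi_c(z,x)=\Phi_c(z,\bar z)+\Phi_c(\bar z,x)$. By this identity, a backward ray ending at $x$ that is calibrated by $\Phi_c(\bar z,\cdot)$ is also calibrated by $\Phi_c(z,\cdot)$. Hence $B$ is a window for $(c,\bar z;c',z')$.

By Lemma \ref{LmAllClasses}, $U$ reaches the static class of $\bar z$. By Lemma \ref{LmGlue} it reaches $c'$, a contradiction.
\end{proof}

\subsection{Global connecting orbits}

\begin{proof}[Proof of Theorem \ref{ThmConnect}]
Call two classes equivalent if they are reached by the same open sets. By Proposition \ref{PropLocal} the equivalence classes are relatively open in $\cC$. Since $\cC$ is connected, all its classes are equivalent. By (R2), $\widetilde\cA(c)$ is upper semi-continuous in $c\in\Pi$. We may therefore move each $c^i$ into $\cC$ while keeping $U_i$ a neighborhood of its Aubry set. We take the $U_i$ open and lift them to $T^*\check M$.

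Let $\phi^t$ be the Hamiltonian flow. We construct relatively open subsets $O_i$ of the energy level and times $t_i$ such that $O_i$ reaches $c^i$ and $\phi^{t_i}(O_i)\subset U_i$. Let $t_1=0$, and let $O_1$ be the part of $U_1$ on the energy level.

Given $O_i$, we know that it also reaches $c^{i+1}$. So it contains a point $\omega$ whose orbit is eventually $c^{i+1}$-semi-static. By (A4), $\phi^{t}(\omega)\in U_{i+1}$ for all large $t$. Choose such a time $t_{i+1}$, as large as desired. Let $O_{i+1}$ be a neighborhood of $\omega$ with $\overline{O_{i+1}}\subset O_i$ and $\phi^{t_{i+1}}(O_{i+1})\subset U_{i+1}$.

The energy level is compact, so the sets $O_i$ have a common point. The projection of its orbit to $T^*\T^n$ is the required orbit.
\end{proof}

\appendix
\section{Facts from Mather theory and weak KAM theory}\label{AppMather}

A $C^2$ Hamiltonian is \emph{Tonelli} if it is superlinear in $y$ and $\partial_y^2H$ is positive definite. Curves are absolutely continuous, and orbits are identified with their projections. The following facts are standard; see \cite{M93,CI,F,Be}. We use the notation of Section \ref{SMain}.

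\begin{enumerate}
\item[(A1)] The number $\al(c)$ is the least constant for which \eqref{EqAction} is nonnegative on all closed curves. It is the same for $\T^n$ and $\check M$. The function $\al$ is convex and superlinear, and it changes by at most $\sup|P|$ when $P$ is added to the Hamiltonian. The function $\Phi_c$ is finite and Lipschitz, vanishes on the diagonal, and satisfies the triangle inequality.

\item[(A2)] A curve is \emph{semi-static} if $A_c(\gamma|_{[s,t]})=\Phi_c(\gamma(s),\gamma(t))$ for all $s<t$. It is then an orbit of energy $\al(c)$. Let $u$ satisfy $u(x')-u(x)\leq\Phi_c(x,x')$ for all $x,x'$. A curve is \emph{calibrated} by $u$ if $u(\gamma(t))-u(\gamma(s))=A_c(\gamma|_{[s,t]})$ for all $s<t$, and it is then semi-static. If two curves calibrated by $u$ meet at a point that is interior to one of them, they have the same velocity there.

\item[(A3)] A curve is \emph{static} if $A_c(\gamma|_{[s,t]})=-\Phi_c(\gamma(t),\gamma(s))$ for all $s<t$. The Aubry set $\widetilde\cA(c)$ is the union of the static orbits defined on $\R$. It is nonempty and compact, and it projects injectively onto $\cA(c)$. A point lies in $\cA(c)$ if and only if closed curves of duration at least $1$ and arbitrarily small action pass through it. If $z\in\cA(c)$ and $D_c(z,x)=0$, then $x\in\cA(c)$. For $z\in\cA(c)$, every point is the end of a backward ray calibrated by $\Phi_c(z,\cdot)$, and the start of a forward ray calibrated by $-\Phi_c(\cdot,z)$.

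\item[(A4)] A forward semi-static ray is asymptotic in phase space to the part of $\widetilde\cA(c)$ over a single static class $S$. It is calibrated by $-\Phi_c(\cdot,z)$ for $z\in S$. If orbit segments of energy $\al(c)$ have bounded action and durations tending to infinity, then their middle thirds contain points that accumulate on $\cA(c)$. Indeed, the time averages over these thirds accumulate on minimizing measures.

\item[(A5)] Let $E>\min\al$, and write $L$ for $L-V$. Comparison with a class that minimizes $\al$ shows that a curve in $\R^n$ from $x$ to $x'$ of duration $t$ satisfies
$$
\int(L+E)\,dt\geq(E-\min\al)\,t-C(1+|x-x'|).
$$
Let $d(x,x')$ be the infimum of the left side over all curves and all durations. For $x\neq x'$ it is attained by an orbit segment of energy $E$. The velocity does not vanish on this energy level.

\item[(A6)] For an integrable Hamiltonian $h(y)$ we have $\al=h$. If $P_k\to0$ in $C^2$ and $c_k\to c$, then the sets $\widetilde\cA(c_k)$ of $h+P_k$ accumulate only on $\T^n\times\{c\}$. This is a case of the upper semi-continuity of the Ma\~n\'e set.
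\end{enumerate}

\end{document}
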